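\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{teoprin}{Theorem}
\newtheorem{teo}{Theorem}[section]
\newtheorem{coro}[teo]{Corollary}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\e}{\epsilon}
\newcommand{\ti}{\tilde\iota}

\title{Structural stability without hyperbolicity\\ in the $C^r$ topology, $1<r<2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every real number $1<r<2$ and every $d\ge2$ we construct a $C^r$ diffeomorphism of the $d$-torus which is $C^r$ structurally stable and does not satisfy Axiom A. So the stability conjecture of Palis and Smale fails in all these topologies, already on a surface.

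The conjugacies depend on the perturbation in a $1/r$-H\"older way. Hence the Lipschitz condition in the theorems on absolute stability cannot be replaced by a H\"older one, however close to $1$ the exponent is. The construction also gives structurally stable circle coverings which are not hyperbolic.
\end{abstract}

\section{Introduction}

A basic problem of differentiable dynamics is to recognize, from the behavior of the derivative, the systems that keep their orbit structure under perturbation. Palis and Smale \cite{PaS} proposed that the structurally stable diffeomorphisms are those satisfying Axiom A and strong transversality, and that the $\Omega$-stable ones are those satisfying Axiom A without cycles. These conditions are sufficient, by the work of Robbin \cite{R1}, Robinson \cite{R2} and Smale \cite{Sm}. In the $C^1$ topology they are also necessary, as Ma\~n\'e \cite{M2} and Palis \cite{Pa} proved. Their arguments rest on perturbation lemmas which are not available in finer topologies. The problem for $r>1$ is discussed by Pujals in \cite{Pu2}, and Gan and Shi \cite{GS} list it as open even for partially hyperbolic systems with one-dimensional center.

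One may instead ask more of the conjugacy. If its distance to the identity is bounded by a multiple of the size of the perturbation, then the system is hyperbolic: this is due to Franks \cite{F2} and Guckenheimer \cite{Gu} for $r=1$ and to Ma\~n\'e \cite{M1} in the $C^r$ topology. Correa and Pujals \cite{CP} asked what survives when this Lipschitz bound becomes a H\"older one. Adapting ideas of Tikhomirov \cite{Ti}, they showed that for $r\ge2$ an exponent bigger than $1/2$ forces hyperbolicity along an invariant line field whose orientation is preserved.

In this article we show that the conjectures are false for $1<r<2$, and that H\"older dependence does not repair them. We use the following notions.

\begin{enumerate}
\item For $r=1+\al$ with $0<\al<1$, a map is $C^r$ if its derivative is $\al$-H\"older. The \emph{$C^r$ topology} is given by the usual norm, the sum of the $C^1$ norm and the H\"older constant of the derivative. We write $d_0$ for the uniform distance.
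\item A $C^r$ map $f$ is \emph{$C^r$ structurally stable} if for every $g$ in a $C^r$ neighborhood of $f$ there is a homeomorphism $\varphi$ with $\varphi\circ f=g\circ\varphi$.
\item It is \emph{$\gamma$-H\"older stable by $C^r$ perturbations} if moreover $\varphi$ can be chosen with $d_0(\varphi,Id)\le C\,d_0(f,g)^\gamma$, where $C$ does not depend on $g$.
\item A diffeomorphism satisfies \emph{Axiom A} if its non-wandering set is hyperbolic and is the closure of the periodic points.
\end{enumerate}

Our main result is the following.

\begin{teoprin}\label{T1}
Let $1<r<2$ and $d\ge2$. There is a $C^r$ diffeomorphism $f$ of $\T^d$ such that:
\begin{enumerate}
\item every diffeomorphism in a $C^r$ neighborhood of $f$ is topologically conjugate to one and the same linear Anosov diffeomorphism;
\item $Df$ preserves a constant line field $E$ and its orientation, and acts on $E$ isometrically over a non-empty compact invariant set.
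\end{enumerate}
\end{teoprin}

By the first item the non-wandering set of $f$ is the whole torus, and by the second it is not hyperbolic. Therefore:

\begin{coro}
For every $1<r<2$ the $C^r$ stability and $\Omega$-stability conjectures are false on every torus of dimension at least two.
\end{coro}

The same example answers the question on H\"older dependence in this range.

\begin{teoprin}\label{T2}
The diffeomorphism of Theorem \ref{T1} is $1/r$-H\"older stable by $C^r$ perturbations.
\end{teoprin}

Since $1/r$ takes every value between $1/2$ and $1$, and translations along $E$ are $C^r$ small perturbations, we conclude:

\begin{coro}
For every $\gamma<1$ there are $r>1$ and a diffeomorphism of $\T^2$ which is $\gamma$-H\"older stable by $C^r$ perturbations and is not Axiom A. Moreover, Theorem 1 of \cite{CP} becomes false if its hypothesis $r\ge2$ is replaced by any $r\in(1,2)$.
\end{coro}

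The range of $r$ is sharp for examples of this kind. For $r=1$ none exists, by \cite{M2}. Our $f$ has a dominated splitting and hyperbolic periodic points, and by the theorem of Pujals and Sambarino \cite{PS} a transitive $C^2$ diffeomorphism of $\T^2$ with these two properties is Anosov. The contrast is clearest in dimension one, where structural stability implies hyperbolicity for $r=1$ by Jakobson \cite{J} and for every integer $r\geq 2$ by Kozlovski, Shen and van Strien \cite{KSS}.

\begin{teoprin}\label{T3}
For every $1<r<2$ there is a $C^r$ structurally stable covering map of the circle which is conjugate to an expanding map and has derivative $1$ on a compact forward invariant set.
\end{teoprin}

We prove nothing about $r\ge2$. The H\"older norm is used in an essential way, and $f$ is not a $C^r$ limit of smooth maps.

Non-hyperbolic systems conjugate to hyperbolic ones have long been known. Katok \cite{K} slows down a fixed point. Enrich \cite{E} and Gogolev \cite{Go} create a topologically transverse tangency, and in \cite{Go} the conjugacy is H\"older. The example of Pujals \cite{Pu1}, recalled in \cite{CP}, has a neutral direction over a minimal set and is the closest to ours in spirit. Our construction also borrows from Denjoy \cite{D}, whose examples exist below $C^2$ and not in $C^2$, and it proceeds by successive local modifications along longer and longer orbits, as in \cite{AK}. What is new is that the conjugacy persists under all small perturbations.

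The reason is as follows. Along $E$ the derivative of $f$ exceeds $1$ by about $\operatorname{dist}(\cdot,K)^\al$, where $K$ is a Cantor set on which the return time to scale $\ell$ is about $\ell^{-\al}$. A perturbation can lower the derivative near $K$. But if it produces a contraction of size $\sigma$ in one return at scale $\ell$, then it moves the orbits by about $\sigma\ell$. They fall into the gaps of $K$, where they gain an expansion of order $\sigma^\al$ in the same time. Since $\al<1$, the gain beats the loss.

In section 2 we construct $f$. Section 3 contains the proof of its stability, and section 4 the proofs of the other two theorems.

\section{The Example - Construction of $f$}

We first build an interval map $T$ with two branches and then insert it in a linear Anosov diffeomorphism. The map $T$ is the limit of maps $T_k$. Each $T_k$ induces on a small interval a copy of a fixed affine horseshoe, and $T_{k+1}$ is obtained by lowering the slope along two orbit segments of this horseshoe. The segments are prescribed by a pair of words.

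Write $r=1+\al$. Fix $\La\in(2,3)$ with $\La^\al<2$ and let $h=(\La-2)/4$. For $a\in\{0,1\}$ put
\[
\tau_a(t)=\La t-a(\La-1),\quad U=[-h,1+h],\quad U_a=\tau_a^{-1}(U),\quad U_a^+=\tau_a^{-1}\big([-\tfrac32h,1+\tfrac32h]\big).
\]
The intervals $U_0^+,U_1^+$ are disjoint and lie in the interior of $U$, and $U_1=U_0+1-1/\La$. Let $\pi(\omega)\in[0,1]$ be the point with itinerary $\omega\in\{0,1\}^{\mathbb N}$. The map $\pi$ is increasing for the lexicographic order. Sequences whose longest common prefix has length $n$ are sent to points at distance comparable to $\La^{-n}$. Fix a smooth function $\chi$ supported in $U_0^+$, with $\chi(t)=t$ on $U_0$ and $\chi'\le1$. Fix also an integer $n_1$, large in terms of $\La$ and $\chi$.

Let $w_0<w_1$ be binary words of the same length $N$, whose longest common prefix has length $m_0>n_1$. For $0\le n\le N$ let $\omega^{a,n}$ be the sequence $w_aw_0w_0\ldots$ with its first $n$ symbols removed, and put
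\[
\la=\frac{\pi(\omega^{1,0})-\pi(\omega^{0,0})}{1-1/\La},
\]
a number comparable to $\La^{-m_0}$. We call the pair \emph{admissible} if:
\begin{itemize}
\item[(W1)] The two words have the same number of ones and the same last symbol.
\item[(W2)] If $n,n'<N$ and $\omega^{a,n},\omega^{b,n'}$ share their first $m_0-n_1$ symbols, then $n=n'$, and either the two sequences are equal or $n\le n_1$.
\item[(W3)] For each $a$ there are two different words, of the same length $n_2\le m_0-n_1$, with the following property. Each is a prefix of some $\omega^{b,n}$ with $1\le n\le N$, and whenever this happens the $n$-th symbol of $w_b$ is $a$.
\end{itemize}
By (W3) each symbol occurs at least twice in each word. By (W2) we have $N\le 2^{m_0-n_1}$, so $N\la\le1/2$ and $\la$ is as small as we need.

\begin{lema}\label{words}
There is an admissible pair with $N\la^\al>1$, which we call \emph{ordinary}. For every large $m$ there is an admissible pair, which we call \emph{special}, with $N=12m+13$, $m_0=11m+4$, $n_2=3$ and such that:
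\begin{itemize}
\item[(W4)] for all $a$ and $n<N$ there is $n^*<N-1$ such that the longest common prefix of $\omega^{a,n}$ and $\omega^{a,n^*}$ has length between $m$ and $2m+3$.
\end{itemize}
\end{lema}

\begin{proof}
For $s\ge n_1$, call \emph{blocks} the words $0^s1x_11x_2\cdots1x_s1$ with $x_i\in\{0,1\}^{s-1}$. They have length $B=s^2+s+1$, and in a concatenation of blocks $0^s$ occurs only at the beginning of each block. Reserve two blocks $\mathsf b_0<\mathsf b_1$ with the same number of ones. For large $s$, the number $M_0=2^{s(s-1)}-2$ of remaining blocks exceeds $\La^{\al B}$. Take a de Bruijn cycle of order $\nu$ in these, that is, a cyclic word of $M_0^\nu$ blocks containing every sequence of $\nu$ blocks exactly once \cite{AB}. Cut it anywhere and insert $\mathsf b_a$ after the first $\nu+2$ blocks to obtain $w_a$.

Here $(\nu+2)B\le m_0<(\nu+3)B$. Any $m_0-n_1$ consecutive symbols contain $\nu$ complete blocks, and these determine the position, whether or not one of them is reserved. Since $w_0$ and $w_1$ differ in one block only, (W2) follows. For (W3) take $n_2=m_0-n_1$ and two positions, after the reserved block, which follow the symbol $a$. Finally $N\ge M_0^\nu$, so $N\la^\al>1$ for large $\nu$.

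For the special pair let $e=1101$ and
\[
w_0=0^{10m}\,e\,0^{m+1}\,e\,0^{m}\,e,\qquad w_1=0^{10m}\,e\,0^{m}\,e\,0^{m+1}\,e .
\]
The first $10m+1$ symbols of $\omega^{a,n}$ locate the long run of zeros and so determine $n$. The two words differ only within five consecutive places. This gives (W2). In (W3) use $110,100$ for $a=0$ and $101,010$ for $a=1$. Each $\omega^{a,n}$ begins with $v0^m$, where $v$ is a possibly empty suffix of $0^{m-1}e$. Both $v0^m1$ and $v0^m0$ occur in $w_a$, which gives (W4).
\end{proof}

Fix the ordinary pair. The integer $m$ is large and will be fixed in Lemma \ref{main}. \emph{From now on $C$, $c$ and the constants implicit in $\asymp$ are positive and independent of $m$, while $c'>0$ and the constants in $O(\cdot)$ may depend on $m$. None of them depends on the level $k$ or on the other parameters introduced later.} We write $N=12m+13$, and assume that this exceeds the length of the ordinary words.

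Put $q_0=\ell_0=1$. At level $k$ use the special pair if $q_k\ell_k^\al>1$ and the ordinary pair otherwise. Let $N_k,\la_k$ be the numbers of that pair, and define
\[
q_{k+1}=N_kq_k,\qquad \ell_{k+1}=\la_k\ell_k,\qquad \eta_k=\La^{1/q_k}-1\asymp 1/q_k .
\]
The special pair has $N\la^\al<1$. Hence special levels occur with bounded gaps, and
\begin{equation}\label{scales}
c'\le q_k\ell_k^\al\le O(1),\qquad q_{k+1}\ell_{k+1}\le \tfrac12 q_k\ell_k .
\end{equation}

We now define smooth maps $T_k$ on $U_0^+\cup U_1^+$ and affine maps $\iota_k$ of slope $\ell_k$. The intervals $I^k_{a,i}=T_k^i\iota_k(U_a)$, $0\le i<q_k$, are the \emph{cells} of level $k$, and $i$ is their \emph{index}. They will have the following properties.
\begin{itemize}
\item $T_k$ has slope $1+\eta_k$ on each cell, and $T_k^{q_k}\circ\iota_k=\iota_k\circ\tau_a$ on $U_a$.
\item Two cells are disjoint, unless they have the same index and coincide. Only the cells of index $0$ meet $\iota_k(U)$.
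\end{itemize}
Start with $\iota_0=Id$ and $T_0=\tau_a$ on $U_a^+$. Given $T_k$, use the pair of level $k$ to define
\[
y_{a,i}=T_k^i\iota_k\pi(\omega^{a,0}),\qquad \varrho_i=\ell_{k+1}\La^{i/q_{k+1}}\qquad(0\le i<q_{k+1}).
\]
The intervals $y_{a,i}+\varrho_iU_0^+$ lie well inside the cells of level $k$, and any two of them are disjoint or coincide. Indeed, suppose that $y_{a,i}$ and $y_{b,i'}$ lie in the same cell, and apply (W2) at their next return to $\iota_k(U)$. There are three cases.
\begin{itemize}
\item The two points are at distance at least $c\La^{n_1}\ell_{k+1}$.
\item They coincide and $i=i'$.
\item We have $i=i'\le n_1q_k$ and $a\ne b$. Then their distance is $(1-1/\La)\ell_{k+1}\La^{i/q_k}$, which exceeds the length $\varrho_i(1+3h)/\La$ of the intervals.
\end{itemize}
So we may define $Q_{k+1}$ to be zero outside these intervals and
\[
Q_{k+1}(y_{a,i}+\varrho_it)=-(\eta_k-\eta_{k+1})\,\varrho_i\,\chi(t)\qquad(t\in U_0^+).
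\]
Put $T_{k+1}=T_k+Q_{k+1}$ and $\iota_{k+1}(t)=y_{0,0}+\ell_{k+1}t$. The new cells are the intervals $y_{a,i}+\varrho_iU_0$. Since $T_k^{q_{k+1}}(y_{a,0})=y_{0,0}$ and $y_{1,0}=\iota_{k+1}(1-1/\La)$, the two properties hold at level $k+1$. Observe that
\begin{equation}\label{Q}
|Q_k|\le C\eta_{k-1}\ell_k,\qquad -(\eta_{k-1}-\eta_k)\le Q_k'\le C\eta_{k-1},\qquad |Q_k''|\le C\eta_{k-1}/\ell_k .
\end{equation}

Let $Q=\sum_{k\geq 1} Q_k$ and $T=T_0+Q$. Let $K$ be the set of points which lie in a cell of every level. We use the notation
\[
K_k=U\cap\iota_k^{-1}(K),\qquad d_K(x)=\operatorname{dist}(x,K),\qquad P_j=T'-T_j'+\eta_j .
\]

\begin{lema}\label{geom}
\begin{enumerate}
\item[(a)] $T$ is $C^r$, $T(K)\subset K$, and $T'=1$ on $K$.
\item[(b)] $T$ maps each cell of level $k$ onto the same interval as $T_k$ does, and $1\le T'\le1+C\eta_k$ on it. The cell meets $K$, at distance at least $c\ell_k$ from its ends.
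\item[(c)] $0\le P_j\le\min(C\eta_j,T'-1)$. If $l\ge j$ and $d_K(x)\ge C\ell_{l+1}$, then $P_j(x)\ge\eta_l$. In particular $P_j\ge c'\min(d_K,\ell_j)^\al$ and $T'-1\ge c'd_K^\al$.
\item[(d)] There is $c_1>0$, independent of $m$, such that each cell $I^k_{a,i}$ contains two disjoint intervals whose intersections with $K$ are non-empty, are contained in $T^i\iota_k(K_k\cap U_a)$, and lie at distance at least $c_1\ell_k$ from the rest of $K$. We call these two sets \emph{clusters}.
\end{enumerate}
\end{lema}

\begin{proof}
By (\ref{scales}) and (\ref{Q}), $|Q_k'(x)-Q_k'(y)|=O(\min(\ell_k^\al,\ell_k^{\al-1}|x-y|))$. The sum over $k$ is $O(|x-y|^\al)$. The rest of (a), (b) and (c) follows from (\ref{Q}), because the support of $Q_{l+1}$ lies well inside the cells of level $l$ and within $C\ell_{l+1}$ of $K$.

For (d), the affine map $\iota_k^{-1}T_k^{q_k-i}$ sends $I^k_{a,i}$ onto $U$. It sends each cell of level $k+1$ in it into the $C\la_k$-neighborhood of a point $\pi(\omega^{b,n})$. Take the points of $K$ in those cells for which $\omega^{b,n}$ begins with one or the other word of (W3). The separation holds because $n_2\le m_0-n_1$ and $n_2$ is bounded independently of $m$. By (W3) these cells, and all deeper cells inside them, are images under $T^i$ of cells contained in $\iota_k(U_a)$. Compactness gives the inclusion.
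\end{proof}

We pass to the torus. Let $L$ be a hyperbolic automorphism of $\T^d$ with exactly one eigenvalue $\La_0$ outside the unit disc, $\La_0>1$; for instance the companion matrix of $t^d-t^{d-1}-\dots-1$. On the universal cover choose linear coordinates $(x,y)\in\R\times\R^{d-1}$ in which $L(x,y)=(\La_0x,Dy)$, scaled so that the box $\{|x|\le5,\ |y|\le7\}$ embeds in the torus. Take lattice vectors $v_0=0$ and $v_1=(\bar x_1,\bar y_1)$ with $\bar x_1>20$ and $|\bar y_1|\le1/4$, and put $\bar x_0=0$. Replacing $L$ by a power, we may assume that $\|D\|\le1/100$ and that there is a smooth function $F$ with
\[
F'\ge\La,\qquad F=\tau_a+\bar x_a\ \text{ on }U_a^+,\qquad F(x)=\La_0x\ \text{ for }|x|\ge4 .
\]
Let $\phi$ be smooth with values in $[0,1]$, equal to $1$ for $|y|\le4$ and to $0$ for $|y|\ge6$. Extend $Q$ by zero. Define $f=L$ outside the box, and inside it
\begin{equation}\label{deff}
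f(x,y)=\big(\La_0x+\phi(y)(F(x)-\La_0x)+\phi(2y)Q(x),\ Dy\big).
\end{equation}
We use the same letter for a map of the torus and for its lift. The first component $f^x$ satisfies $\partial_xf^x\ge1$. So $f$ is a $C^r$ diffeomorphism, homotopic to $L$, which preserves the horizontal line field $E$ and its orientation. For $x\in U_a^+$ and $|y|\le2$, the first coordinate of $f(x,y)-v_a$ is $T(x)$ and the second has norm less than $1/2$. Therefore $K\times\{|y|\le1\}$ is forward invariant in the torus, and on its maximal invariant subset $Df$ is an isometry on $E$. This is item 2 of Theorem \ref{T1}.

\section{Structural Stability - Proof of Theorem 1}

The theorem will follow from the fact that every nearby map stretches almost horizontal arcs, although possibly not at an exponential rate. We prove this level by level. If the perturbed map reproduces the structure of level $k$, the Main Lemma bounds its expansion from below in terms of the distance of the orbit to $K$. Then either all orbits keep away from $K$, and we have uniform expansion, or some orbit stays very close to $K$. In the second case that orbit forces the structure of level $k+1$ to be reproduced as well.

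Let $\e>0$ be small. A \emph{graph} is the graph of a function $\Gamma:\R\to\R^{d-1}$ such that $|\Gamma'|\le\e^2$ and $\Gamma'$ has $\al$-H\"older constant at most $\e$. Let $g$ be $C^r$ close to $f$, at a distance small compared with $\e^2$. Since $\partial_xf^x\ge1$ and $\|D\|\le1/100$, the usual graph transform computation shows that $g$ maps graphs to graphs, and that it at least halves the vertical distance from a point to a graph. We measure lengths on graphs by the coordinate $x$. The \emph{weight} of an orbit segment that starts on a graph is the logarithm of the derivative along the graph.

\begin{prop}\label{grow}
If $\e$ is small enough, the forward iterates of any non-trivial arc of a graph have unbounded length.
\end{prop}

A \emph{plaque} is the part over $U$ of a graph, provided that it lies in $|y|\le2$; we identify points which differ by a lattice vector. The image of the part of a plaque $\Gamma$ over $U_a^+$ contains a new plaque, which we say is obtained from $\Gamma$ by the branch $a$. In the coordinate $x$, $g$ acts on that part by a map $S=T+X_\Gamma$. If $g$ is close enough to $f$, then
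\begin{equation}\label{X}
\|X_\Gamma\|_{C^r}\le\e,\qquad \|X_\Gamma-X_{\tilde\Gamma}\|_{C^1}\le\e\mu^n,
\end{equation}
the latter whenever $\Gamma$ and $\tilde\Gamma$ are obtained from two plaques by the same $n$ branches. Here $\mu=\mu(\al)<1$. The second bound holds because the two plaques are $4\cdot 2^{-n}$ close, hence exponentially $C^1$ close by interpolation.

Let $\theta>0$ be small in terms of $m$, and $\e$ small in terms of $\theta$. Put
\[
\delta=\theta^{1-\al/2},\qquad c_0=c_1/20,
\]
so that $\theta\ll\delta$ and $\theta^\al\delta\ll\theta$. Let $V_k\subset U_0\cup U_1$ be the $\delta$-neighborhood of $K_k$. For $t\in V_k$ write
\[
p_i(t)=T^i\iota_k(t),\qquad R_k(t)=\iota_k^{-1}p_{q_k}(t).
\]
Then $\ell_k\le p_i'\le C\ell_k$, and $\log p_i'$ has $\al$-H\"older constant $O(1)$. By (W1), the itineraries of length $q_k$ of these points all end with the same word of length $q_{k-1}$ (we set $q_{-1}=0$).

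A \emph{frame} of level $k$ is an increasing affine map $\ti_k$, with $\ti_0=Id$. A \emph{$k$-pass} of \emph{type} $a$ and \emph{coordinate} $t\in V_k\cap U_a$ is an orbit segment $x_0,\dots,x_{q_k}$ of the maps $S$ which starts at $x_0=\ti_k(t)$, on a plaque obtained from some plaque by the branches of that common final word. Its \emph{landing coordinate} is $\ti_k^{-1}(x_{q_k})$, and its \emph{sizes} are the numbers $s_i=x_i'(t)/\ell_k$. A \emph{$k$-run} is a sequence of consecutive $k$-passes along one orbit.

A \emph{phase} of level $k$ is a pair $(a,i)$ with $0\le i<q_k$. Its \emph{displacement} is the supremum of $|x_i(t)-p_i(t)|$ over all $k$-passes of type $a$. Its \emph{parent} is the phase of level $k-1$ of the point $p_i(t)$. The phases of level $0$ have displacement $0$ and are called \emph{good}. A phase of level $k\geq1$ is \emph{good} if its parent is good and its displacement is at most $c_0\ell_{k+1}$. Otherwise it is \emph{bad}, and it is \emph{critical} if it is bad with a good parent. Let $\kappa_kq_k$ be the number of critical phases of level $k$, and let $\beta_k=\kappa_0+\dots+\kappa_k$. At most $\beta_kq_k$ phases of each type are bad.

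We say that $(H_k)$ holds if frames have been chosen so that, for every $j\le k$:
\begin{itemize}
\item[(H1)] $|\ti_{j-1}^{-1}\ti_j-\iota_{j-1}^{-1}\iota_j|\le C_0\theta$ on $U$, if $j\ge1$;
\item[(H2)] a $j$-pass of coordinate $t$ lands within $\theta$ of $R_j(t)$;
\item[(H3)] $\beta_j\le\theta$, and all but at most $\theta q_j$ phases of each type have displacement at most $\theta\ell_j$.
\end{itemize}
The constant $C_0$ depends only on $\La$ and comes from the proof of Lemma \ref{track}. For any given $k$, $(H_k)$ holds with $\ti_j=\iota_j$ if $\e$ is small.

Assume $(H_{k-1})$, and (H1) at level $k$. Then $k$-passes are well defined. Each one is a $(k-1)$-run whose types spell $w_a$ and whose coordinates are within $O(\theta)$ of those of the orbit $p_i(t)$. Indeed, the latter are within $C\la_{k-1}\delta\le\delta/2$ of $K_{k-1}$. This includes the last landing coordinate, which therefore lies in $V_{k-1}$. The errors add up geometrically as we descend, so at every lower level the coordinates are within $O(\theta)$ of those of $p_i(t)$. It also follows that a phase of level $k$ with a good parent has displacement at most $2c_0\ell_k$.

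\begin{lema}\label{dist}
Assume $(H_k)$.
\begin{enumerate}
\item[(i)] At good and at critical phases $s_i\asymp1$. Along each $k$-pass, $\sum_{\rm bad}(s_i+s_i^{-1})\le C\beta_kq_k$.
\item[(ii)] For each type there are numbers $A_i>0$, $0\le i\le q_k$, such that two passes of this type on the same plaque satisfy
\[
x_i(t)-x_i(t')=(1+O(\theta^\al))\,A_i\,(p_i(t)-p_i(t')).
\]
\item[(iii)] $A_{q_k}/A_0=1+O(\theta^\al)$, and $A_i=1+O(\theta^\al)$ at phases with displacement at most $\theta\ell_k$. The weight of a pass is $\log R_k'(t)+O(\theta^\al)$.
\end{enumerate}
Moreover, (ii) holds at level $k+1$ for any frame which satisfies (H1).
\end{lema}

\begin{proof}
We use induction; level $0$ is clear. The chain rule and the H\"older bound on $\log p_i'$ show that (ii) at one level implies (ii) at the next, with a larger constant. This gives the last sentence. It also gives a provisional form of (ii) at level $k$, of which we use only that its error is below $1/10$.

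Consider a phase with displacement at most $2c_0\ell_k$, and take $t,t'$ with $p_i(t),p_i(t')$ in the two clusters. We get $1/2\le A_i\le2$, and so $s_i\asymp1$. Now fix a $k$-pass and one of its subpasses of level $j\le k$. Along it, $s_i$ is a constant multiple of the size of level $j$. So $s_i$ takes comparable values at all times whose phase of level $j$ is good or critical. At least half of the times of the subpass are good and a proportion at most $\kappa_j$ is critical. Each bad time is critical at exactly one level, so summing over the subpasses and over $j$,
\[
\sum_{\rm bad}s_i^{\pm1}\le C\beta_k\sum_{\rm all}s_i^{\pm1}\le C\beta_k\Big(Cq_k+\sum_{\rm bad}s_i^{\pm1}\Big).
\]
As $\beta_k\le\theta$, this proves (i).

In particular $s_i^{\pm1}\le Cq_k$, so the derivative along any part of a pass is at most $Cq_k^2$. On the other hand, by (\ref{X}), the maps used by two passes of the same type differ by at most $\e\mu^{q_{k-1}}$. Hence two passes with the same coordinate on different plaques remain $O(\e\ell_k^n)$ close, for every fixed $n$. \emph{In all comparisons of passes below, the change of plaque thus adds an error $O(\e)$ per pass, relative to the scale under consideration, and we omit plaques from the notation.}

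To prove (ii), let $J_i$ be the interval between $x_i(t)$ and $x_i(t')$, and $J_i^0$ the one between $p_i(t)$ and $p_i(t')$. In one step $\log(|J_i|/|J_i^0|)$ increases by the logarithm of the mean of $S'$ on $J_i$, minus the logarithm of the mean of $T'$ on $J_i^0$. If the displacement is at most $\theta\ell_k$, this increment is independent of the two passes up to $O((\theta^\al+\e)\eta_k)$. At any other phase it is independent of them up to $O((1+s_i)\eta_k)$. By (i) and (H3) the errors add up to $O(\theta^\al)$, with a constant that does not depend on the provisional one. Finally, (iii) follows from (ii) and (H2) by using again a point of each cluster.
\end{proof}

The next lemma says that a displacement cannot be hidden by sending points of $K$ to other points of $K$.

\begin{lema}\label{gap}
There are $c_2>0$ and $n_3$, independent of $m$, such that $(H_k)$ implies the following.
\begin{enumerate}
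\item[(i)] Take a family of $k$-passes whose coordinates are $c_2\la_k$-dense in $K_k$. For each critical phase $(a,i)$, one of them has type $a$ and satisfies $d_K(x_i)\ge c_2\ell_{k+1}$.
\item[(ii)] Let $l\le k-n_3$. In any $k$-pass, the times at which the phase of level $l$ is critical and $d_K(x_i)\ge c_2\ell_{l+1}$ form a proportion at least $N^{-n_3}\kappa_l$.
\end{enumerate}
\end{lema}

\begin{proof}
Suppose that (i) fails and put $\varrho=c_2\ell_{k+1}$. By Lemma \ref{dist}, at this phase
\[
x_i(t)-p_i(t)=\mathcal A(p_i(t))+O(\theta^\al\ell_k)
\]
for an affine function $\mathcal A$ of slope at most $1$ in absolute value. Let $[e_1,e_2]$ and $[e_3,e_4]$, with $e_2<e_3$, be the convex hulls of the clusters. For each $e_n$ the family has a pass of type $a$ with $|p_i(t)-e_n|\le C\varrho$. Its point $x_i$ is within $\varrho$ of $K$. The displacement is at most $2c_0\ell_k$, so $x_i$ is within $\varrho$ of the same cluster. Hence
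\[
\mathcal A(e_1),\ \mathcal A(e_3)\ge-C\varrho,\qquad \mathcal A(e_2),\ \mathcal A(e_4)\le C\varrho .
\]
The pairs $(e_1,e_4)$ and $(e_2,e_3)$ bound the slope of $\mathcal A$ from both sides by $C\varrho/\ell_k$. Thus $|\mathcal A|\le C\varrho$ on the cell. For small $c_2$ the phase is then good, a contradiction.

A pass of level $l+n_3$ contains passes of both types of level $l+n_3-1$. So the coordinates of its $l$-passes, of which there are at most $N^{n_3}$, are $(C\ell_{l+n_3-1}/\ell_l+O(\theta))$-dense in $K_l$. For a suitable $n_3$, (i) applies to them at level $l$, and (ii) follows.
\end{proof}

For a $k$-run we put
\[
k_1=k-n_3,\qquad \Pi=\sum_i\min(d_K(x_i),\ell_k)^\al .
\]
We also choose an orbit $(p_i)$ of $T$ which goes through the cells of level $k$ given by the phases of the run. It exists because each cell is mapped onto the next, and the last one onto $\iota_k(U)$. Put $u_i=x_i-p_i$. If the phase of level $l\le k$ at time $i$ is good or critical, then $|u_i|\le C\ell_l$.

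We come to the main estimate. It is here that the special levels and the inequality $\al<1$, in the form of the decay of $q_k\ell_k$, are used.

\begin{lema}[Main Lemma]\label{main}
If $m$ is large enough, the following holds. Let $M>n_3$, let $k$ be large in terms of $M$, and assume $(H_k)$. Then a $k$-run of $n$ passes has weight at least
\[
c'\,\Pi-O\big(n2^{-M}+nN^M\e+\theta^\al\big).
\]
\end{lema}

\begin{proof}
Choose a special level $j$ with $M\le k-j\le M+O(1)$. In this proof the words good and bad and the sizes $s_i$ refer to level $j$, unless another level is named. Write $S=\hat S+G$, where $\hat S=T_j+X$ and $G=T-T_j$. By (\ref{scales}) and (\ref{Q}),
\begin{equation}\label{G}
|G|\le C\eta_j\ell_{j+1},\qquad |G'|\le C\eta_j,\qquad |T_j''|\le CN\eta_j/\ell_j .
\end{equation}
Since $G'=P_j-\eta_j$ and $1+\eta_j-\e\le\hat S'\le C$, we have
\begin{equation}\label{split}
\log S'(x_i)\ge\xi_i+cP_j(x_i)-C\e\eta_j,\qquad\text{where}\quad \xi_i=\log\frac{\hat S'(x_i)}{1+\eta_j}.
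\end{equation}
We must show that the sum of the $\xi_i$ cannot cancel the sum of the $P_j(x_i)$.

For at least half of the indices $i_0<q_j$, both phases $(0,i_0)$ and $(1,i_0)$ are good and have displacement at most $\theta\ell_j$. Choose one for which
\begin{equation}\label{section}
\sum_{i\equiv i_0\ ({\rm mod}\ q_j)}|u_i|\le\frac2{q_j}\sum_{\rm good}|u_i| .
\end{equation}
A \emph{return} is the part of the run between index $i_0$ of a $j$-pass and index $i_0$ of the next one. The returns cover the run except for two end pieces. By Lemma \ref{dist}(iii) the end pieces have total weight at least $-O(\theta^\al)$. They lie in $j$-passes with coordinates within $O(\theta+\ell_k/\ell_j)$ of $K_j$. So by (H3) and Lemma \ref{geom}(c), the sum of $P_j$ over them is $O(\theta^\al+2^{-M})$.

By (W4) each return has a \emph{partner}: a return which starts in the same $(j+1)$-pass and has the same phases, such that, marking its points with a star, the difference $\Delta_i^0=p_i^*-p_i$ satisfies
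\[
c\La^{-2m}\ell_j\le|\Delta_i^0|\le C\La^{-m}\ell_j .
\]
Here we use that $\la_j\asymp\La^{-11m}$. A return is the partner of at most $N$ returns. By Lemma \ref{dist}, $\Delta_i=x_i^*-x_i$ satisfies $|\Delta_i|\asymp s_i|\Delta_i^0|$. Let $Y_i$ be the mean of $\hat S'$ between $x_i$ and $x_i^*$, and let $g_i$ and $g_i^0$ be the means of $G'$ between $x_i,x_i^*$ and between $p_i,p_i^*$. Then $\Delta_{i+1}/\Delta_i=Y_i+g_i$ and $\Delta^0_{i+1}/\Delta^0_i=1+\eta_j+g^0_i$. Therefore
\begin{equation}\label{ruler}
\log\frac{\Delta_{i+1}}{\Delta^0_{i+1}}-\log\frac{\Delta_i}{\Delta_i^0}=\xi_i+\mathcal E_i,
\end{equation}
where
\[
|\mathcal E_i|\le C\big(|Y_i-\hat S'(x_i)|+|g_i-g_i^0|+|g_i^0|\,|Y_i-1-\eta_j|\big).
\]
We estimate $\mathcal E_i$, leaving aside terms which add up to $O(\e)$ per return. At a good time, $x_i$ and $x_i^*$ lie in one cell of level $j$, where $T_j'=1+\eta_j$. Moreover $|u_i|,|u_i^*|\le C\ell_{j+1}\ll|\Delta_i^0|$. So only $g_i-g_i^0$ counts, and
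\[
|\mathcal E_i|\le C\eta_j\La^{2m}(|u_i|+|u_i^*|)/\ell_j .
\]
At a bad time, (\ref{G}) gives
\[
|Y_i-\hat S'(x_i)|\le CN\eta_j\La^{-m}s_i,\qquad |g_i|\le C\eta_j\La^{-9m}s_i^{-1},\qquad |g_i^0|\le C\eta_j\La^{-9m},
\]
and so $|\mathcal E_i|\le CN\La^{-m}\eta_j(s_i+s_i^{-1})$.

Add (\ref{ruler}) over each return. The boundary terms are at most $C\La^{2m}(|u_i|+|u_i^*|)/\ell_j$, and (\ref{section}) controls their sum. Using Lemma \ref{dist}(i) we obtain
\[
\Big|\sum_{\rm returns}\xi_i\Big|\le CN^2\eta_j\Big(\La^{-m}\beta_j\,nq_k+\frac{\La^{2m}}{\ell_j}\sum_{\rm good}|u_i|\Big)+O(nN^M\e).
\]
A good time is either critical at some level $l$ with $j<l\le k_1$, or good at level $k_1$. Hence
\[
\sum_{\rm good}|u_i|\le Cnq_k\Big(\sum_{j<l\le k_1}\kappa_l\ell_l+\ell_{k_1}\Big).
\]
By (\ref{scales}), $\eta_j\ell_l/\ell_j\le CN\La^{-11m}\eta_l$ for $l>j$, and $q_k\eta_j\ell_{k_1}/\ell_j=O(2^{-M})$. So
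\begin{equation}\label{loss}
\Big|\sum_{\rm returns}\xi_i\Big|\le CN^3\La^{-m}\,nq_k\sum_{l\le k_1}\kappa_l\,\eta_{\max(j,l)}+O(n2^{-M}+nN^M\e).
\end{equation}

On the other hand, by Lemma \ref{geom}(c), $d_K(x)\ge c_2\ell_{l+1}$ implies $P_j(x)\ge cN^{-C}\eta_{\max(j,l)}$. The sets of times given by Lemma \ref{gap}(ii) for different $l$ are disjoint. Thus
\begin{equation}\label{gain}
\sum_iP_j(x_i)\ge cN^{-C}\,nq_k\sum_{l\le k_1}\kappa_l\,\eta_{\max(j,l)} .
\end{equation}
Recall that $N=12m+13$ and that $c,C$ do not depend on $m$. We now fix $m$ so large that the first term in (\ref{loss}) is at most half of the sum $c\sum P_j(x_i)$ coming from (\ref{split}). The other half is at least $c'\Pi$, by Lemma \ref{geom}(c).
\end{proof}

We next show that an orbit which stays very close to $K$ rebuilds the following level.

\begin{lema}\label{track}
Given a small $\theta$, there are $n_*$, $k_*$ and $0<\Pi_0\le\theta$ such that the following holds for all small $\e$. If $k\ge k_*$, $(H_k)$ holds, and some $k$-run of $n_*$ passes has $\Pi\le\Pi_0$, then there is a frame of level $k+1$ for which $(H_{k+1})$ holds.
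\end{lema}

\begin{proof}
Choose $\zeta_1\ll\theta$, and $k'>k+2$ with $\ell_{k'-1}\le\zeta_1\ell_k$. Then choose $\zeta\ll\ell_{k'}/\ell_k$, and levels $j_0+2<j<k_1$ with
\[
q_j/q_k\le\zeta,\qquad q_j\ell_j\le\zeta\,q_{j_0}\ell_{j_0},\qquad \ell_k\ll\ell_j .
\]
By (\ref{scales}), the numbers $\zeta_1,\zeta$ and the differences between these levels can be taken independent of $k$. Take $n_*$ with $n_*q_k\ge6q_{k'}$ for all $k$. We write $o(\cdot)$ for quantities which, with these choices fixed, are negligible as $\Pi_0,\e\to0$, uniformly in $k$.

By Lemma \ref{gap}(ii), $\beta_{k_1}=o(1)$. Also, only $o(q_k)$ times of the run have $d_K(x_i)>\zeta\ell_k$. Call a phase of level $j_0$ \emph{regular} if, at every time of the run with this phase, $d_K(x_i)\le\zeta\ell_k$ and the phase of level $k_1$ is good. We call those times regular too. At them $u_i=O(\ell_k)$. Only $o(q_{j_0})$ phases are not regular. By Lemma \ref{dist}(i), the sizes of level $j_0$ satisfy, in each $j_0$-pass,
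\begin{equation}\label{irr}
\sum_{\text{not regular}}(s_i+s_i^{-1})=o(q_{j_0}).
\end{equation}
Fix an index $i_0<q_{j_0}$ which is regular for both types.

\medskip\noindent\emph{Step 1. Nearby parts of the run are displaced alike.} A \emph{piece} is a part of the run which goes from a regular time to another one and lies in two consecutive $j_0$-passes. Take two pieces with the same phases of level $j_0$. Mark the second with a star, count time from their beginning, and put $\Delta_i=x_i^*-x_i$ and $\Delta_i^0=p_i^*-p_i$. For each phase fix one point $x$ of a pass with this phase. Put $b_i=1+X'(x)$ if the phase is regular and $b_i=S'(x)$ if not. Define $\mathcal R_i$ by
\[
\Delta_{i+1}=b_i\Delta_i+(\Delta^0_{i+1}-\Delta_i^0)+\mathcal R_i .
\]
At a regular time $T'=1+O(\eta_k)$ between $x_i$ and $p_i$, so $\mathcal R_i=O(\eta_k\ell_k+\e\eta_{j_0}\ell_{j_0})$. At any other time $\mathcal R_i=O(\eta_{j_0}\ell_{j_0}(1+s_i^{1+\al}))$.

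The products $B_i=b_0\cdots b_{i-1}$ depend only on the phases. They are comparable with $s_i$, since $T'=1+O(\eta_{j_0})$ at the points chosen for the regular phases. Solving the recursion and using (\ref{irr}), we find for every regular $n$
\begin{equation}\label{var}
\begin{split}
(u_n^*-u_0^*)-(u_n-u_0)={}&-\Delta_n(B_n^{-1}-1)+\sum_{\substack{1\le i\le n\\ \text{regular}}}(\Delta_i^0-\Delta_{i-1}^0)(B_i^{-1}-1)\\
&+O(q_{j_0}\eta_k\ell_k)+o(\ell_k).
\end{split}
\end{equation}
Here $|\Delta_i^0-\Delta^0_{i-1}|\le C\eta_{j_0}|\Delta_i^0|$.

Given the first piece, we can choose the second in another cell of level $j_0+2$, because each symbol occurs twice in each word. Then $|\Delta^0_i|\ge c'\ell_{j_0}$, while the left side of (\ref{var}) is $O(\ell_k)$. Gronwall's inequality gives
\[
B_n^{-1}-1=O(\ell_k/\ell_{j_0})\qquad\text{at all regular times.}
\]
Now apply (\ref{var}) to two pieces with $\Delta_i^0=O(\ell_j)$. Its right side is $O(\ell_j\ell_k/\ell_{j_0}+q_{j_0}\eta_k\ell_k)+o(\ell_k)$. Adding $O(q_j/q_{j_0})$ such estimates, we get:
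\begin{itemize}
\item[($*$)] Let two parts of the run, of length at most $2q_j$, go between regular times and have the same phases of level $j_0$, with $p_i^*-p_i=O(\ell_j)$ throughout. Then the increments of $u$ along them differ by $O(\zeta\ell_k)$.
\end{itemize}

\noindent\emph{Step 2. The run follows the cells of level $k'$.} Shift all passes forward by $i_0$ steps. By ($*$), the increment of $u$ along a shifted $(j-1)$-pass depends only on its type, up to $O(\zeta\ell_k)$. By (W1), the increments along shifted $j$-passes are then all equal up to $O(\zeta\ell_k)$. A sum of $q_k/q_j\ge1/\zeta$ consecutive ones is $O(\ell_k)$. So each of them is $O(\zeta\ell_k)$.

Let $i_n=nq_j+i_0$. Along $q_j$ steps and within $O(\ell_k)$ of $K$, the derivative of $T^{q_j}$ is $1+O(\zeta)$. Hence $x_{i_{n+1}}=T^{q_j}(x_{i_n})+O(\zeta\ell_k)$. Take $z_n\in K$ within $\zeta\ell_k$ of $x_{i_n}$. Then $z_{n+1}$ and $T^{q_j}(z_n)$ are points of $K$ at distance $O(\zeta\ell_k)\ll\ell_{k'}$, so they lie in the same cell of level $k'$.

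Consequently the cells of level $k'$ containing the points $T^i(z_n)$, $0\le i<q_j$, follow each other like those of a true orbit. Take an orbit $(\bar p_i)$ of $T$ through these cells, and a \emph{window} of time in which their index makes three complete cycles from $0$ to $q_{k'}-1$. With $\bar u_i=x_i-\bar p_i$, we have $\bar u_{i_n}=O(\ell_{k'})$. Also $\bar p_i-p_i=O(\ell_k)$, so $\bar p$ has the same phases of level $j$ as the run. The difference $\bar p_i-p_i$ changes by $O(\zeta\ell_k)$ in $2q_j$ steps, so ($*$) holds for $\bar u$.

\medskip\noindent\emph{Step 3. At the regular times of the window, $\bar u_i=O(\zeta_1\ell_k)$.} Fix a phase of level $j$ which lies over a regular phase. Apply ($*$) between a time with this phase and the time $i_n$ of the same $j$-pass. We see that the values of $\bar u$ at this phase all agree up to $O(\zeta_1\ell_k)$. For each end of a cluster of its cell, the window has a time with this phase at which $\bar p_i$ is $O(\ell_{k'-1})$ close to that end. At such a time $x_i$ is within $\zeta\ell_k$ of $K$, hence of the cluster. The right end bounds the common value from above and the left end bounds it from below.

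\medskip\noindent\emph{Step 4. The new frame.} Let $k_1<l\le k$. Each $l$-pass in the window has a regular time with displacement at most $\theta\ell_l$. At that time $\bar p_i$ lies in the cell of level $l$ of the pass. So $\bar p$ has the same phases of level $l$ as the run, and their coordinates differ by at most $2\theta$. Thus Lemma \ref{gap}(i) applies at level $l$: each critical phase produces a time with $d_K(x_i)>\zeta\ell_k$. We conclude that $\beta_k=o(1)$.

Consider the times of the window, other than the first, at which $\bar p_i=\iota_{k+1}(\bar t)$ for some $\bar t\in U$. These values $\bar t$ are $O(\zeta_1)$ close to $K_{k+1}$ and $O(\zeta_1)$-dense in it. At all these times a $k$-pass of one and the same type begins, and $i_0$ steps later the time is regular. By Lemma \ref{dist}(i), the sizes of level $k$ satisfy
\[
\sum_{i<i_0}(1+s_i)=O(q_{j_0})+o(q_k)=O(\zeta q_k).
\]
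So on these starting points the first $i_0$ steps, of $S$ as well as of $T$, have distortion $O(\zeta)$, and are affine up to $O(\zeta\ell_k)$. By Step 3 there is therefore an increasing affine map $\ti_{k+1}$ such that at each of these times
\begin{equation}\label{frame}
x_i=\ti_{k+1}(\bar t+O(\zeta_1)).
\end{equation}
Compare with the coordinates of level $k$, for one $\bar t$ in $U_0$ and one in $U_1$. The two affine maps in (H1) differ by at most $3\theta$ at a point of $U_0$ and at a point of $U_1$. This gives (H1), with $C_0$ depending only on $\La$. The window is now a $(k+1)$-run, apart from its first $q_{k+1}$ steps, and Lemma \ref{dist}(ii) holds at level $k+1$.

At a phase of level $k+1$ over a regular phase, the passes of the window satisfy $x_i(t)-p_i(t)=O(\zeta_1\ell_{k+1})$. Two of them near different clusters give $A_i=1+O(\theta^\al)$. Any other $(k+1)$-pass has its coordinate within $2\delta$ of that of a pass of the window. So the displacement of the phase is at most
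\[
O(\zeta_1+\e+\theta^\al\delta)\,\ell_{k+1}\le\theta\ell_{k+1}.
\]
Such a phase is not critical. Hence $\kappa_{k+1}=o(1)$, and (H3) holds. By (\ref{frame}), the passes of the window land within $O(\zeta_1)$ of $R_{k+1}(t)$, and the same argument gives (H2).
\end{proof}

We can now fix the parameters. After $m$ we choose $\theta$, and then $n_*$ and $\Pi_0$. Next we choose $M$, and $k_*$ large enough for both Lemma \ref{main} and Lemma \ref{track}. Last we choose $\e$. We require that $(H_{k_*})$ hold, and that the error per pass in Lemma \ref{main} be at most $c'\Pi_0/(2n_*)$.

Starting from $k_*$, apply Lemma \ref{track} for as long as possible. Either we obtain frames of all levels, or we stop at a \emph{last level}, at which every run of $n_*$ passes has $\Pi>\Pi_0$. In the second case there are, by convention, no passes of higher level.

A \emph{$k$-string} is a $k$-run none of whose passes starts at the beginning of a $(k+1)$-pass. It is convenient to call $(-1)$-pass any single step of an orbit on a graph, so that a $(-1)$-string is a sequence of consecutive steps which are not $0$-passes. For $k\ge0$, a finite $k$-run is \emph{complete} if its last landing coordinate is not in $V_k$, that is, if it cannot be continued.

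\begin{lema}\label{strings}
There is $\gamma_0>0$ such that a $k$-string of $n$ passes has weight at least $\gamma_0n-O(\theta^\al)$. A complete run has weight at least $c'\delta^\al$.
\end{lema}

\begin{proof}
Let $k\ge0$. By Lemma \ref{dist}(iii), every $k$-pass has weight at least $-O(\theta^\al)$. If it lands at distance at least $c'\delta$ from $K_k$, then $d_K(p_i(t))\ge c'\delta\ell_k$ for all $i$, because $K$ is forward invariant and $p_i'\asymp\ell_k$. By Lemma \ref{geom}(c) and (\ref{scales}), and since $\theta\ll\delta$, such a pass has weight at least $c'\delta^\al$.

At the last level, the claim on strings is Lemma \ref{main} together with the choice of parameters. At any other level $k\ge0$, suppose that $N_k+1$ consecutive passes have coordinates within $c'\delta$ of $K_k$. As in Step 2 above, the nearest points of $K_k$ follow the cells of level $k+1$. So one of these passes, other than the first, starts near a cell of level $k+1$ and index $0$. By (H1), if $c'$ is small, a $(k+1)$-pass begins there. Hence among any $N_k+2$ consecutive passes of a string, one has weight at least $c'\delta^\al\gg\theta^\al$. The claim follows.

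For $k=-1$, a step which is not a $0$-pass has weight at least $c'\delta^\al$ by (\ref{deff}), unless it starts at a point with $x\in V_0$ and $1<|y|\le3$. In that case its weight is at least $-O(\e)$, and the next point lies in the box with $|y|\le1$. So this case does not occur twice in a row.

For complete runs we use downward induction on the level. It can start, since a given finite run contains no passes of high level. Scan a complete $k$-run, and each time a $(k+1)$-pass begins, follow that $(k+1)$-run until it is complete. This cuts the $k$-run into $k$-strings and complete $(k+1)$-runs. A $(k+1)$-pass ends at a point whose coordinate of level $k$ is in $V_k$, so the last pass of the $k$-run belongs to a string. That pass has weight at least $c'\delta^\al$. Each complete $(k+1)$-run makes up for the loss $O(\theta^\al)$ of the string before it. So the total is at least $c'\delta^\al-O(\theta^\al)$, with a constant $c'$ which comes from the last pass alone and therefore does not deteriorate in the induction.
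\end{proof}

\begin{proof}[Proof of Proposition \ref{grow}]
Suppose that the iterates of an arc $I$ have bounded length. For $z\in I$, regard its forward orbit as a $(-1)$-run. Cut it into strings and runs of the next level as in the last proof, allowing an infinite final run, and repeat at every level. The \emph{depth} of $z$ at time $n$ is the supremum of the levels $k$ such that step $n$ belongs to a $k$-pass of this decomposition.

Let the depth be $k<\infty$. At each level from $-1$ to $k$, the part of the current run already traversed consists of strings and complete runs of the next level. Let $\nu_n$ be the total number of passes in these strings, plus the number of these complete runs. What remains is part of a $k$-pass, made of at most $N$ passes of each lower level. By Lemma \ref{strings}, for some $\gamma_1>0$ the weight of the first $n$ steps is at least
\begin{equation}\label{total}
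\gamma_1\nu_n-O(\theta^\al)(k+2).
\end{equation}
For fixed $z$ and $k_0$, we have $\nu_n\to\infty$ along the times of depth at most $k_0$. Indeed, otherwise the orbit would end with an infinite run of each level up to $k_0+1$, and there would be no such large times.

By Lemma \ref{dist}, the points of all the $k$-passes have their $x$ coordinates in a set of measure $O(q_k\ell_k)=O(2^{-k})$. The arc $g^n(I)$ meets a bounded number of translates of the box. By (\ref{total}), at points of depth $k$ the derivative of $g^n$ along $I$ is at least $c(2/3)^k$. So the points of $I$ with depth $k$ at time $n$ have measure at most a constant times $(3/4)^k$, uniformly in $n$, and those of infinite depth have measure zero.

Choose $k_0$ such that, at every time, at least half of $I$ has depth at most $k_0$. For any number $Z$, the set of points which at time $n$ have depth at most $k_0$ and derivative at most $Z$ has measure tending to zero, by (\ref{total}) and dominated convergence. So $g^n(I)$ has length at least $Z|I|/3$ for large $n$. This is a contradiction.
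\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Item 2 was proved in section 2. For item 1 we use the following theorem of Franks \cite{F1}. If a homeomorphism $g$ of the torus is homotopic to a hyperbolic automorphism $L$, there is a continuous surjection $\psi_g$, homotopic to the identity, with $\psi_g\circ g=L\circ\psi_g$. Its lift is at bounded distance from the identity. So if the lift identifies two points $z\neq z'$, their full orbits under $g$ stay at bounded distance.

Suppose that this happens for some $g$ close to $f$. Take the horizontal line through $g^{-n}(z)$ and iterate it $n$ times. We get a graph through $z$ whose vertical distance to $z'$ is at most a constant times $2^{-n}$. By the Arzel\`a--Ascoli theorem, some graph contains both $z$ and $z'$. The iterates of the arc between them are arcs of graphs with endpoints at bounded distance, against Proposition \ref{grow}. Hence the lift of $\psi_g$ is injective, and $\psi_g$ is a homeomorphism which conjugates $g$ to $L$.
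\end{proof}

\section{H\"older Stability - Proof of Theorems 2 and 3}

Once the conjugacies are known to exist, their distance to the identity is controlled by the way $f$ itself stretches horizontal segments.

\begin{lema}\label{stretch}
For all $x$, $y$ and $s>0$ we have $f^x(x+s,y)-f^x(x,y)\ge s+c'\min(s,1)^r$.
\end{lema}

\begin{proof}
Let $f_k$ be given by (\ref{deff}) with $Q_1+\dots+Q_k$ in place of $Q$. By (\ref{Q}), $\partial_xf_k^x\ge1+\eta_k$ and $|f-f_k|\le C\eta_k\ell_{k+1}$. Take the least $k\ge 0$ with $s\ge4C\ell_{k+1}$. The left side is then at least $s+\eta_ks/2$, and $\eta_k\ge c'\min(s,1)^\al$ by (\ref{scales}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\varphi=\psi_g^{-1}\circ\psi_f$ and $\varrho=d_0(f,g)$. Choose lifts such that $g$ is close to $f$, $\varphi\circ f=g\circ\varphi$, and $\varphi-Id$ is bounded. Given $z$, the sequence
\[
(\Delta x_n,\Delta y_n)=g^n(\varphi(z))-f^n(z),\qquad n\in\Z,
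\]
is bounded. From $|\Delta y_{n+1}|\le|\Delta y_n|/100+O(\varrho)$ we get $\Delta y_n=O(\varrho)$ for all $n$. Then Lemma \ref{stretch} gives
\[
|\Delta x_{n+1}|\ge|\Delta x_n|+c'\min(|\Delta x_n|,1)^r-O(\varrho).
\]
If $|\Delta x_0|$ exceeded a large multiple of $\varrho^{1/r}$, the sequence $|\Delta x_n|$ would grow at least linearly. Hence $d_0(\varphi,Id)=O(\varrho^{1/r})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Work on $\R/20\Z$. Take $\bar x_1=40$ and a large integer $\La_0$, and choose $F$ as in section 2. Let $f=F+Q$ on $[-10,10]$, extended by $f(x+20)=f(x)+20\La_0$. This is a $C^r$ covering map of the circle, and $f'=1$ on the forward invariant set $K$.

For $g$ close to $f$, section 3 applies with the variable $y$ deleted, there being a single plaque. So every interval has iterates of unbounded length under the lift of $g$. The monotone map $\lim_n\La_0^{-n}g^n$ semiconjugates $g$ to $x\mapsto\La_0x$ and is at bounded distance from the identity. An interval on which it is constant would have iterates of bounded length. It is therefore a conjugacy.
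\end{proof}

\end{document}
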